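\documentclass[12pt]{amsart}
\usepackage{fullpage, amsmath, amsthm, amssymb, enumerate, hyperref}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\OO{{\mathcal O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Divisibility, units, and a short proof of undecidability for some totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof, from textbook results, of Springer's theorem on the undecidability of totally imaginary quadratic extensions of totally real subfields of $F^{(d)}_{ab}$. The new step is that two divisibility conditions cut out $\{-n,\dots,n\}$ from the set of all totally real algebraic integers. The same argument defines $\NN$ in the ring of integers of every totally real field.
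\end{abstract}
\maketitle

\section{Introduction}

By the work of G\"odel and Church, the first-order theory of $(\NN,+,\cdot)$ is undecidable, and hence so is that of any ring in which $\NN=\{0,1,2,\dots\}$ is definable. Julia Robinson found a definition of $\NN$ in every number field \cite{jr-F}. In infinite degree the picture is mixed. The field of all totally real numbers is decidable \cite{fhv}, although its ring of integers is not \cite{jr}.

\begin{problem}
In which infinite algebraic extensions of $\QQ$ can $\NN$ be defined?
\end{problem}

For a number field $F$, write $F^{(d)}$ for the field generated by the extensions of $F$ of degree at most $d$, and $F^{(d)}_{ab}$ for the largest abelian extension of $F$ inside it. Mart\'{\i}nez-Ranero, Utreras and Videla \cite{mruv} showed that $\QQ^{(2)}$ is undecidable. Springer \cite{sp20} extended this to every totally imaginary quadratic extension $L$ of an infinite totally real field $K\subseteq F^{(d)}_{ab}$, provided that $K$ contains the roots of a nonconstant polynomial family of monic integer polynomials with constant term $\pm1$. He uses power sums of these roots and Kamke's theorem on Waring's problem to define in $\OO_L$ a set $W$ with $\NN\subseteq W\subseteq\OO_K$. The Northcott property of $F^{(d)}_{ab}$ \cite{bz,vv} then yields large definable finite sets, so $\OO_L$ is undecidable by Henson's criterion \cite[\S3.3]{vdd}. The passage to $L$ rests on Shlapentokh's definition of $\OO_L$ in $L$ \cite{shlap}, which extends work of Videla \cite{vid}.

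The most direct proof previously known to us comes from the work of Mazur, Rubin and Shlapentokh \cite{mrs24}. They define a subset of $\OO_L$ by a congruence between units. For the fields above they prove that this set is a ring, that it is totally real, and finally that it equals $\ZZ$. The last step takes norms down to a number field and compares the rank of its unit group with its degree, modulo powers of a prime $p$. It requires that $L$ be \emph{non-big}, meaning that for some $p$ only a bounded power of $p$ divides the degrees of the number fields in $L$. The passage to $L$ again uses \cite{shlap}. More recently, Springer \cite{sp26} proved $\OO_L$ undecidable when the Julia Robinson number of $\OO_K$ is $\infty$ or an attained minimum equal to $4$. Mazur, Rubin and Shlapentokh \cite{mrs26} treated the rings of integers of all abelian extensions of $\QQ$, using the well-ordering of the houses of cyclotomic integers.

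We prove Springer's theorem in the following form, in which the family of polynomials is not needed. It is a case of Theorem \ref{full-thm}.

\begin{theorem*}
Let $F$ be a number field, let $d\geq2$, and let $K\subseteq F^{(d)}_{ab}$ be a totally real field of infinite degree over $\QQ$. Then every totally imaginary quadratic extension $L$ of $K$ has undecidable first-order theory.
\end{theorem*}

The new ingredient is Lemma \ref{interval-lem}. For each $n$ there are positive integers $a,b,c$ such that the only totally real algebraic integers $y$ with
$$
y^2+1\mid a \qquad\text{and}\qquad y^2+c\mid b
$$
are $-n,\dots,n$. This takes one congruence and one inequality. It follows that \emph{any} definable set between $\ZZ$ and $\OO_K$ gives a definition of $\NN$, whatever the totally real field $K$ may be. So we need not identify the set of \cite{mrs24}, or even know that it is a ring. Nor do we need heights, Julia Robinson numbers, Waring's problem or Henson's criterion. We also replace the appeal to \cite{shlap} by a short direct argument. The deepest number theory used is the Hasse--Minkowski theorem and Dirichlet's unit theorem.

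The other ideas are borrowed, although we give their proofs in full. Our definition of $\OO_L$ in $L$ adapts Poonen's definition for number fields \cite{poonen}; see \cite{daans} for related variants. The inductive formula in Lemma \ref{key-lem} follows Julia Robinson \cite{jr-F,jr}. Lemmas \ref{real-lem} and \ref{W-lem} are essentially contained in \cite[\S2]{sp24} and \cite[Propositions 2.3 and 2.11]{mrs24}. Finally, turning a congruence into an equality by a bound on size is a familiar device in work on Hilbert's Tenth Problem, for instance in \cite{dpr,denef}.

\section{A Sufficient Condition For Undecidability}

From now on $K$ is a totally real algebraic extension of $\QQ$, and $L=K(\sqrt\delta)$ is a totally imaginary quadratic extension, so that $\delta\in K$ is totally negative. Definability is in the language of rings, without parameters. We first reduce from $L$ to $\OO_L$, and then give a condition under which $\NN$ is definable in $\OO_L$.

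\subsection{Defining the ring of integers}

Say that $L$ has \emph{finite local degrees} if the compositum $\QQ_p\,\sigma(L)$ is finite over $\QQ_p$ for every prime $p$ and every embedding $\sigma:L\to\overline{\QQ}_p$. For nonzero $a,b$, put
$$
Q_{a,b}=aY_1^2+bY_2^2-abY_3^2 .
$$
We use two standard facts about this form \cite[Chapter VI, \S\S2--3]{lam}.

\begin{enumerate}
\item[(Q1)] Let $E$ be a finite extension of $\QQ_p$. The square classes of $E^\times$ are open. For all $a,b\in E^\times$, the form $Q_{a,b}$ represents every nonsquare of $E$. For some $a,b\in E^\times$, it represents no nonzero square.
\item[(Q2)] Let $M$ be a number field and $a,b\in M^\times$. For all but finitely many places $v$, the form $Q_{a,b}$ represents every element of $M_v$. An element of $M$ represented by $Q_{a,b}$ over every $M_v$ is represented over $M$ (Hasse--Minkowski).
\end{enumerate}
The last two assertions of (Q1) hold because $E$ has exactly one anisotropic quaternary form up to isometry, and it has the shape $Y_0^2-Q_{a,b}$, so its determinant is a square.

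\begin{lemma}
\label{local-lem}
Let $E$ be a finite extension of $\QQ_p$ with valuation ring $\OO_E$, and let
$$
S(E)=\{s\in E: s^2-4s\text{ is not a square in }E\}.
$$
Then $S(E)$ is an open subset of $\OO_E$, and every $x\in\OO_E$ is a difference of two elements of $S(E)$.
\end{lemma}
\begin{proof}
Openness follows from (Q1). We have $s\in S(E)$ exactly when $X^2-sX+s$ is irreducible over $E$. In that case both roots have absolute value $|s|^{1/2}$. Their sum is $s$, so $|s|\leq|s|^{1/2}$ and $s\in\OO_E$.

Let $\FF_q$ be the residue field, and let $D$ be the set of $r\in\FF_q$ for which $X^2-rX+r$ is irreducible. Then $S(E)$ contains every lift of every element of $D$. By Eisenstein's criterion it also contains a lift of $0$, namely a uniformizer.

If $r\notin D$, then $X^2-rX+r$ has a root $1+z$ with $z\in\FF_q^\times$, and $r=2+z+z^{-1}$. Since $z$ and $z^{-1}$ give the same value, there are at most $(q+1)/2$ such $r$, and $0$ is one of them. Thus $D$ is nonempty and $D\cup\{0\}$ has more than $q/2$ elements. By the pigeonhole principle, the residue of $x$ is $r-r'$ with $r,r'\in D\cup\{0\}$. We may assume that one of $r,r'$ lies in $D$, since a zero residue can be written with $r=r'\in D$. Lift the other one to $S(E)$. The equation $x=s-s'$ then determines a lift of the one in $D$, and that lift also lies in $S(E)$.
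\end{proof}

\begin{theorem}
\label{definability}
If $L$ has finite local degrees, then $\OO_L$ is definable in $L$. Explicitly, $x\in L$ lies in $\OO_L$ if and only if, for all $a,b\in L^\times$, it is a difference of two elements of
$$
T_{a,b}=\{s\in L: Q_{a,b}\text{ represents }s^2-4s\text{ over }L\}.
$$
(Here $0$ always counts as represented.)
\end{theorem}
\begin{proof}
Let $x\in\OO_L$ and $a,b\in L^\times$. The number field $M=\QQ(x,a,b,\sqrt\delta)$ has no real places. By (Q2), the form $Q_{a,b}$ represents all of $M_v$ for $v$ outside a finite set $\Sigma$ of finite places. By Lemma \ref{local-lem} and weak approximation, there is an $s\in M$ such that $s$ and $s-x$ lie in $S(M_v)$ for all $v\in\Sigma$. Now (Q1) and Hasse--Minkowski show that $s$ and $s-x$ lie in $T_{a,b}$.

If $x\notin\OO_L$, embed $L$ in some $\overline{\QQ}_p$ so that $|x|>1$. The field $E=\QQ_pL$ is finite over $\QQ_p$, and $L$ is dense in it, so $L$ meets every square class of $E^\times$. By (Q1) we can therefore choose $a,b\in L^\times$ such that $Q_{a,b}$ represents no nonzero square of $E$. Then $T_{a,b}\subseteq S(E)\cup\{0,4\}\subseteq\OO_E$, and $x$ is not a difference of two elements of $T_{a,b}$.
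\end{proof}

\subsection{Totally real integers}

The rest of the proof relies on the fact that a nonzero algebraic integer has norm at least $1$ in absolute value. We use it in the following form.
\begin{enumerate}
\item[$(*)$] An algebraic integer is zero if all its conjugates have absolute value less than $1$. In particular, it is zero if infinitely many positive integers divide it.
\end{enumerate}

\begin{lemma}
\label{interval-lem}
Given $n\in\NN$, put
$$
a=\prod_{k=0}^n(k^2+1),\qquad c=a^{n+2}+1,\qquad b=\prod_{k=0}^n(k^2+c).
$$
A totally real algebraic integer $y$ satisfies $y^2+1\mid a$ and $y^2+c\mid b$ if and only if $y\in\{-n,\dots,n\}$.
\end{lemma}
\begin{proof}
The integers $-n,\dots,n$ clearly satisfy both conditions. Conversely, suppose that $y$ does, and let $P=\prod_{k=0}^n(k^2-y^2)$. Modulo $y^2+c$ we have $P\equiv b\equiv0$. Hence
$$
\beta=\frac{P}{y^2+c}\cdot\left(\frac{a}{y^2+1}\right)^{n+1}
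$$
is an algebraic integer. Every conjugate $t$ of $y$ is real, so $|k^2-t^2|\leq(k^2+1)(t^2+1)$. The corresponding conjugate of $\beta$ therefore has absolute value
$$
\frac{a^{n+1}}{t^2+c}\,\prod_{k=0}^n\frac{|k^2-t^2|}{t^2+1}\leq\frac{a^{n+2}}{c}<1.
$$
By $(*)$ we get $\beta=0$. Thus $P=0$, and $y=\pm k$ for some $0\leq k\leq n$.
\end{proof}

\subsection{Passing to totally imaginary fields}

To apply Lemma \ref{interval-lem} inside $\OO_L$, we only have to confine $y$ to a definable set of totally real numbers which contains $\ZZ$.

\begin{lemma}
\label{key-lem}
Let $\OO$ be $\OO_K$ or $\OO_L$. If some set $W$ with $\ZZ\subseteq W\subseteq\OO_K$ is definable in $\OO$, then $\NN$ is definable in $\OO$.
\end{lemma}
\begin{proof}
For $a,b,c\in\OO$, let
$$
I_{a,b,c}=\{y\in W: y^2+1\mid a\ \text{ and }\ y^2+c\mid b\}.
$$
We claim that $x\in\OO$ lies in $\NN$ if and only if
$$
\exists a,b,c\ \Big[\,a\neq0\ \wedge\ 0\in I_{a,b,c}\ \wedge\ \forall y\in I_{a,b,c}\ \big(y=x\ \vee\ y+1\in I_{a,b,c}\big)\Big].
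$$
If $x=n\in\NN$, then Lemma \ref{interval-lem} gives positive integers $a,b,c$ with $I_{a,b,c}=\{-n,\dots,n\}$, and the formula holds. Suppose that it holds for some $x\notin\NN$. Then $\NN\subseteq I_{a,b,c}$ by induction, so $k^2+1$ divides $a$ for every $k\in\NN$. By $(*)$, this contradicts $a\neq0$.
\end{proof}

\section{A totally real set from the group of units}

It remains to supply $W$. Write $x\mapsto\bar x$ for the nontrivial automorphism of $L/K$. Every embedding $\sigma:L\to\CC$ maps $K$ to the real axis and $\sqrt\delta$ to the imaginary axis, so $\sigma(\bar x)$ is the complex conjugate of $\sigma(x)$. Following \cite{sp24,mrs24}, consider the sets
\begin{align*}
U&=\{u\in\OO_L^\times: 3\mid u-1\},\\
W&=\{x\in\OO_L:\forall u\in U\ \exists v\in U\ \ v\equiv1+(u-1)x \bmod (u-1)^2\}.
\end{align*}
Both are definable in $\OO_L$, and $U$ is a group.

\begin{lemma}
\label{real-lem}
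The group $U$ is contained in $K$.
\end{lemma}
\begin{proof}
If $u\in U$, then $(u-\bar u)/(3u)$ is an algebraic integer whose conjugates have absolute value at most $2/3$. Hence $u=\bar u$ by $(*)$.
\end{proof}

\begin{lemma}
\label{W-lem}
If $K\neq\QQ$, then $\ZZ\subseteq W\subseteq\OO_K$.
\end{lemma}
\begin{proof}
For $n\in\ZZ$ and $u\in U$ we have $u^n\equiv1+(u-1)n \bmod (u-1)^2$. Thus $\ZZ\subseteq W$.

Let $x\in W$ and $u\in U\setminus\{1\}$, and take $v$ as in the definition of $W$. Conjugation fixes $u$ and $v$ by Lemma \ref{real-lem}, so subtracting the congruence from its conjugate gives $u-1\mid x-\bar x$. Since $K\neq\QQ$ is totally real, Dirichlet's unit theorem provides a unit $\varepsilon\in\OO_K^\times$ of infinite order. For each $m\geq1$, the ring $\OO_{\QQ(\varepsilon)}/(3m)$ is finite, so some positive power $u$ of $\varepsilon$ is congruent to $1$ modulo $3m$. This $u$ lies in $U\setminus\{1\}$. Hence $3m\mid x-\bar x$ for every $m$, and $x=\bar x$ by $(*)$.
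\end{proof}

We can now conclude, first for rings of integers and then for fields.

\begin{theorem}
\label{main-thm}
Let $K$ be any totally real field. Then $\NN$ is definable in $\OO_K$. If $K\neq\QQ$, then $\NN$ is also definable in $\OO_L$ for every totally imaginary quadratic extension $L$ of $K$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{key-lem}, with $W=\OO_K$ in the first case and with the set from Lemma \ref{W-lem} in the second.
\end{proof}

\begin{theorem}
\label{full-thm}
Let $L$ be a totally imaginary quadratic extension of a totally real field $K\neq\QQ$. If $L$ has finite local degrees, then $\NN$ is definable in $L$, and so the first-order theory of $L$ is undecidable. This applies whenever $K\subseteq F^{(d)}$ for a number field $F$ and an integer $d\geq2$. In particular, the Main Theorem holds.
\end{theorem}
\begin{proof}
The first assertion follows from Theorems \ref{definability} and \ref{main-thm}. Now suppose that $K\subseteq F^{(d)}$, and extend a given embedding $\sigma:L\to\overline{\QQ}_p$ to $\overline{\QQ}$. The $p$-adic field $\QQ_p\,\sigma(F)$ has only finitely many extensions of degree at most $d$ in $\overline{\QQ}_p$ \cite[Chapter II, \S5]{lang}. Their compositum is finite over $\QQ_p$ and contains $\sigma(F^{(d)})$. Adjoining $\sigma(\sqrt\delta)$ gives a finite extension of $\QQ_p$ which contains $\sigma(L)$.
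\end{proof}

\section{Examples}

\subsection{Undecidable fields}
\begin{enumerate}
\item For $d\geq2$, the abelian field $\QQ^{(d)}_{ab}$ contains $\sqrt{-1}$ and $\sqrt2$. It is therefore a totally imaginary quadratic extension of a totally real field other than $\QQ$. Theorem \ref{full-thm} recovers its undecidability, proved in \cite{mruv} for $d=2$ and in \cite{sp20} for all $d$.

\item Theorem \ref{full-thm} also applies to some big fields. Let $p_1,p_2,\dots$ be the primes. For each $n\geq2$, choose a prime $\ell>p_n$ which splits completely in $\QQ(\zeta_{2n},p_1^{1/n},\dots,p_n^{1/n})$, and let $K_n$ be the subfield of $\QQ(\zeta_\ell)$ of degree $n$. Since $-1,p_1,\dots,p_n$ are $n$-th powers modulo $\ell$, the field $K_n$ is totally real and $p_1,\dots,p_n$ split completely in it. Let $K$ be the compositum of all the $K_n$. Then $K(\sqrt{-1})$ has finite local degrees, so it is undecidable, and it contains number fields of every degree.
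\end{enumerate}

\subsection{Undecidable rings of integers}
\begin{enumerate}
\item By Theorem \ref{main-thm}, the ring of integers of every totally real field is undecidable. This was conjectured by Julia Robinson (see \cite[Remark 2.13]{mrs24}), and we know of no earlier proof.

\item An abelian extension of $\QQ$ is either totally real or a totally imaginary quadratic extension of a totally real field. The imaginary quadratic case being classical \cite{jr-F}, Theorem \ref{main-thm} shows that its ring of integers is undecidable. This was proved in \cite{sp26} for the maximal abelian extension and in \cite{mrs26} in general.
\end{enumerate}

\end{document}
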